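\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\RS}{\operatorname{RS}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}

\title{Certifying Reed--Solomon Codes:\\ The List-Decoding Radius in Polynomial Time}
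\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed list size $L$ and every $\eps>0$, we give a deterministic algorithm that takes an arbitrary Reed--Solomon code of length $n$ over a prime field $\F$ and determines its list-decoding radius for list size $L$ to within $\eps$. It also produces a received word and $L+1$ codewords that exhibit this radius. The running time is polynomial in $n$ and $\log|\F|$, and any finite field of characteristic $\Omega(n)$ is allowed. The algorithm extends to local coordinate-wise linear properties in general, including list recovery and, in time polynomial in $|\F|$, line decoding.

The reason is structural. There are exponentially many agreement patterns, but on any evaluation set they give rise to only $n^{O(1)}$ obstructions, and we show how to list them. It also follows that every set of $\Gamma n$ points, for a constant $\Gamma$, contains an efficiently computable set of $n$ points whose code approaches the generalized Singleton bound.

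The recent constructions of Alrabiah, Goyal and Guruswami and of Yuan and Zhu give sufficient conditions for an evaluation set to be good. Our algorithm applies to every set, good or bad, including the multiplicative subgroups used in proof systems.
\end{abstract}

\section{Introduction}

A Reed--Solomon (RS) code is specified by a field $\F$, a dimension $k$ and distinct evaluation points $A=(\alpha_1,\dots,\alpha_n)\in\F^n$:
\[
\RS_\F(A,k)=\{(f(\alpha_1),\dots,f(\alpha_n)) : f\in\F[X],\ \deg f<k\}.
\]
Its rate is $R=k/n$. Its minimum distance does not depend on $A$, but its behavior under list decoding does. Let $\rho_L(C)$ be the smallest relative radius of a Hamming ball containing $L+1$ codewords of $C$. Thus $C$ is $(\delta,L)$-list-decodable exactly when $\delta<\rho_L(C)$. For large $L$, the Johnson bound places $\rho_L$ above roughly $1-\sqrt R$. The generalized Singleton bound (GSB) of Shangguan and Tamo~\cite{ST20} places it below $\frac{L}{L+1}(1-R)+O(1/n)$.

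\paragraph{Good evaluation points.}
Generic points attain the GSB~\cite{BGM23}, and random points approach it over fields of quadratic~\cite{GZ23} and even linear size~\cite{AGL24}. Chatterjee et al.~\cite{CGG26} gave deterministic constructions beyond the Johnson radius over very large fields. Alrabiah, Goyal and Guruswami~\cite{AGG26a} constructed points approaching the GSB in extension fields of polynomial size. Most recently, Yuan and Zhu~\cite{YZ26} reached prime fields of linear size. They showed that it suffices for $A$ to grow little under logarithmically many additive or multiplicative shifts, as a progression does.

\paragraph{Arbitrary evaluation points.}
Brakensiek, Chen, Putterman, Zhang and Zheng~\cite{BCPZZ26} showed that RS codes over prime fields can be decoded up to radius $1-R-\eps$ on every evaluation set, with lists of polynomial size; see also~\cite{Jer26,HKS26}. Lists of polynomial size do occur for full-length codes~\cite{AGG26b}. So $\rho_L$ really varies with $A$, even over prime fields.

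\paragraph{Certifying a given code.}
Applications often prescribe the evaluation points. Proof systems use multiplicative subgroups, which none of the constructions above covers, and the list-decoding challenge of~\cite{ABF26} asks for the decoding radius of such a code. It is noted in~\cite{AGG26a} that no efficient way was known to certify that a given set is good. This suggests the following question.
\begin{quote}
\emph{Given a Reed--Solomon code, can one efficiently find out how well it is list-decodable?}
\end{quote}
For general linear codes the case $L=1$ is the minimum distance problem, which is NP-hard, under randomized reductions, even with additive error $\Omega(n)$~\cite{DMS03}. For RS codes one can try all $2^{(L+1)n}$ agreement patterns. To our knowledge, no polynomial-time algorithm was known even for $L=2$. We give one for every fixed $L$.

\subsection{Our results}

\begin{theorem}[The list-decoding radius in polynomial time]\label{thm:main}
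Fix $L\ge1$ and $0<\eps<1$. There is a deterministic algorithm that is given a code $C=\RS_\F(A,k)$ with $|C|>L$, over a finite field of characteristic at least $\eps n$, and runs in time $(n\log|\F|)^{O_{L,\eps}(1)}$. It outputs a word $y\in\F^n$ and $L+1$ distinct codewords within relative distance $\rho_L(C)+\eps$ of $y$.
\end{theorem}

If the farthest of these codewords is at distance $\rho$, then $\rho-\eps\le\rho_L(C)\le\rho$. There is no slack in the dimension $k$ or in the list size $L$.

We prove this for local coordinate-wise linear (LCL) properties, in the sense of Levi, Mosheiff and Shagrithaya~\cite{LMS25}. We use the following formulation.

\begin{definition}[Systems, profiles and witnesses]\label{def:system}
A \emph{system} of locality $a$ and size $K$ consists of a set $\cT$ of at most $K$ labels, a subspace $W_t\subseteq\F^a$ for each label $t$, and a family $\cU$ of at most $K$ \emph{forbidden} subspaces of $\F^a$. One label $\bot$ has $W_\bot=\F^a$. A \emph{profile} is a map $\pi:[n]\to\cT$, and its \emph{type} is $\nu(\pi)=(|\pi^{-1}(t)|)_{t\in\cT}$. Put
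\[
M(\pi)=\{g\in\F[X]^a : g(\alpha_i)\in W_{\pi(i)}\text{ for all }i\in[n]\}.
\]
A \emph{witness} for $\pi$ is a vector $f\in M(\pi)$ of degree less than $k$ that lies in no $U\otimes\F(X)$ with $U\in\cU$.
\end{definition}

For list decoding, $f$ is a tuple of messages, $\pi(i)$ records which of them agree with the received word at position $i$, and $\cU$ forces them to be distinct.

\begin{theorem}[Local properties of a given code]\label{thm:local}
Fix $a,K\ge1$ and $0<\eps<1$. Given $\RS_\F(A,k)$ over a finite field of characteristic at least $\eps n$, and a system of locality $a$ and size $K$, one can compute deterministically in time $(n\log|\F|)^{O_{a,K,\eps}(1)}$ a list of profiles, each with a witness, such that the following holds. For every profile $\pi$ that has a witness, the list contains a profile $\pi'$ with $\|\nu(\pi)-\nu(\pi')\|_1\le\eps n$.
\end{theorem}

Both theorems rest on a structural fact. Let $d_1\le\dots\le d_a$ be the degrees of a reduced basis of the $\F[X]$-module $M(\pi)$. When $d_{r+1}-d_r\ge\eta n$, we call the $\F(X)$-span of the first $r$ basis vectors an \emph{$\eta$-obstruction}. For example, a rational function of degree $e$ that takes values in $\{0,1,\infty\}$ at $2e+\eta n$ of the evaluation points gives an $\eta$-obstruction with $a=2$.

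\begin{theorem}[Polynomially many obstructions]\label{thm:enum}
Fix $a,K\ge1$ and $0<\eta<1$, and let $n$ be sufficiently large. Let $\F$ have characteristic zero or at least $\eta n$. For any $n$ distinct points and any system of locality $a$ and size $K$, all profiles together have at most $n^{O_{a,K,\eta}(1)}$ distinct $\eta$-obstructions. If $\F$ is finite, a set of $n^{O_{a,K,\eta}(1)}$ subspaces containing all of them can be computed deterministically in time $(n\log|\F|)^{O_{a,K,\eta}(1)}$.
\end{theorem}

With the obstructions in hand, random puncturing can be derandomized inside any prescribed domain.

\begin{theorem}[Explicit puncturing of any domain]\label{thm:puncture}
For all $L\ge1$ and $0<\eps<1$ there is a constant $\Gamma$ with the following property for all sufficiently large $n$. Given any $\Gamma n$ points of a finite field of characteristic at least $\eps n$, one can select $n$ of them, deterministically in time $(n\log|\F|)^{O_{L,\eps}(1)}$, so that for every $k\le n$ the resulting RS code is $(\frac{L}{L+1}(1-R)-\eps,\,L)$-average-radius list-decodable.
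\end{theorem}

\paragraph{Comparison with earlier work.}
The theorems of~\cite{AGG26a,YZ26} say nothing about a set that fails their hypotheses, whereas Theorem~\ref{thm:main} applies to all sets. The decoder of~\cite{BCPZZ26} handles one received word, whereas $\rho_L$ is a minimum over all $|\F|^n$ of them.

Our debt to~\cite{YZ26} is substantial. Yuan and Zhu find a gap in the degrees of $M(\pi)$, extend the interpolation of~\cite{BCPZZ26} to vectors, and deduce a differential equation for ratios of minors. Section~\ref{sec:ode} is a self-contained version of that argument for arbitrary evaluation sets. They go on to use shift invariance, which we do not have. The new steps are the enumeration in Section~\ref{sec:enum} and the passage from obstructions back to witnesses in Section~\ref{sec:witness}.

\paragraph{What is not proved.}
We do not show that multiplicative subgroups, or all evaluation sets in characteristic much larger than $n$, have constant list size up to capacity. Our algorithm answers this question one code at a time, for fixed $L$ and up to $\eps$ in the radius. The exponent in the running time is enormous, so there is no consequence for practical parameters. Growing list sizes and small characteristic are not covered.

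\subsection{Technical overview}

\paragraph{One equation for all patterns.}
Suppose $f=Tz$, where $T=X-\alpha$. The Hasse derivatives satisfy $f^{[s]}=Tz^{[s]}+z^{[s-1]}$. So each factor of a differential monomial either picks up a power of $T$ or loses one unit of weight. Monomials of reduced weight are rare, and therefore it costs few linear conditions to make a differential polynomial vanish to high order whenever $f(\alpha)=0$. It is then affordable to impose these conditions for every label at every point. The result is a single differential equation satisfied by the ratios of Pl\"ucker coordinates of every obstruction.

\paragraph{Obstructions are rigid.}
A solution of the equation is determined by $O(1)$ Taylor coefficients. Trying all their values would cost $|\F|^{O(1)}$. Instead we show that the gap in the degrees leaves an obstruction no first-order deformation that preserves its incidences. Its parameters are therefore a nonsingular solution of $O(1)$ equations, taken from a fixed family of $O(n)$ polynomials. We try all choices of equations.

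\paragraph{From obstructions to witnesses.}
An obstruction does not determine its profile, and it controls degrees only up to $O(\eta n)$, while $k$ must be respected exactly. We first drop a few constraints, so that the relevant part of $M(\pi)$ splits into a piece with room to spare and a quotient with no constraints at all. Having room to spare is expressed by linear inequalities in the profile, one for each obstruction. A linear program finds a fractional profile, which we round.

\subsection{Organization}
Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:main} derives Theorems~\ref{thm:main} and~\ref{thm:puncture} and further consequences. Section~\ref{sec:witness} deduces Theorem~\ref{thm:local} from Theorem~\ref{thm:enum}, which is proved in Sections~\ref{sec:ode} and~\ref{sec:enum}.

\section{Preliminaries}\label{sec:prelim}

Implied constants depend only on the fixed parameters. We take $n$ to be sufficiently large, since for bounded $n$ one can try all profiles. A code is $(\delta,L)$-average-radius list-decodable if any $L+1$ distinct codewords have average relative distance greater than $\delta$ from any word. The degree of a polynomial vector is the largest degree of an entry. A subscript $<m$ restricts to elements of degree less than $m$.

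\subsection{Polynomial modules and degree}

We use standard facts about submodules $M\subseteq\F[X]^a$; see~\cite{Kai80,MS03}. If $M$ has rank $r$, it has a \emph{reduced} basis $g_1,\dots,g_r$, computable in polynomial time. This means that the leading coefficient vectors are linearly independent, or equivalently that
\[
\deg\sum_j c_jg_j=\max_j(\deg c_j+\deg g_j)\qquad(c_j\in\F[X]).
\]
The sorted degrees $d_1\le\dots\le d_r$ of the $g_j$ are the \emph{degrees of $M$}. The elements of degree at most $x$ span the same $\F(X)$-space as the $g_j$ with $d_j\le x$, and
\begin{equation}\label{eq:dim}
\dim_\F M_{<m}=\sum_j\max(m-d_j,0).
\end{equation}
Put $d(M)=\sum_jd_j$. This is the degree of the wedge product of any basis. If $M\subseteq M'$ have the same rank, then $d_j(M')\le d_j(M)$ for all $j$, and $d(M)=d(M')+\dim_\F M'/M$.

\begin{lemma}[Popov form~\cite{Kai80,MS03}]\label{lem:popov}
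A submodule of $\F[X]^N$ of rank $N$ has a reduced basis $q_1,\dots,q_N$ in which the $j$th coordinate of every $q_\ell$ has degree at most $\deg q_j$.
\end{lemma}

For a subspace $V\subseteq\F(X)^a$, put $\bar V=V\cap\F[X]^a$, $\deg V=d(\bar V)$ and $V(\alpha)=\{g(\alpha):g\in\bar V\}$. For a profile $\pi$, put $\Delta_\pi(V)=d(M(\pi)\cap V)$. The Chinese remainder theorem gives
\begin{equation}\label{eq:Delta}
\Delta_\pi(V)=\deg V+\sum_{i=1}^n\dim\frac{V(\alpha_i)+W_{\pi(i)}}{W_{\pi(i)}}.
\end{equation}
In particular $d(M(\pi))=\sum_i\codim W_{\pi(i)}$. Since $M(\pi)$ contains $\prod_{\pi(i)\ne\bot}(X-\alpha_i)\cdot\F[X]^a$, each of its degrees is at most the number of labels different from $\bot$.

\begin{lemma}[Comparing two subspaces]\label{lem:compare}
Let $V'\subseteq V$, let $t=\dim V-\dim V'$, and let $x$ be real.
\begin{enumerate}[label=(\roman*)]
\item If all degrees of $M(\pi)\cap V$ are at most $x$, then $\Delta_\pi(V)-\Delta_\pi(V')\le tx$.
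\item If $V'=V\cap V^*$, where $V^*$ is spanned by the elements of $M(\pi)$ of degree at most $x$, then $\Delta_\pi(V)-\Delta_\pi(V')\ge tx$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $M=M(\pi)$. For (i), extend a basis of $M\cap V'$ to an $\F(X)$-basis of $V$ using $t$ vectors from a reduced basis of $M\cap V$. The wedge product of all these vectors has degree at most $\Delta_\pi(V')+tx$. It is a nonzero polynomial multiple of the wedge product of a basis of $M\cap V$.

For (ii), let $m$ be large. By~\eqref{eq:dim}, the quotient $(M\cap V)_{<m}/(M\cap V')_{<m}$ has dimension $tm-\Delta_\pi(V)+\Delta_\pi(V')$. Expand its elements in a reduced basis of $M$ and keep the coefficients of the basis vectors of degree greater than $x$. This map is injective, and each coefficient ranges over a space of dimension at most $m-x$. The image lies in a $t$-dimensional $\F(X)$-subspace, which projects injectively to some $t$ coordinates. So the dimension is at most $t(m-x)$.
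\end{proof}

\begin{definition}[Cuts]\label{def:cut}
Fix $\eta$, a profile $\pi$ and a real $x$. By pigeonhole there is an $x'\in[x,x+a\eta n]$ such that no degree of $M(\pi)$ lies in $(x',x'+\eta n]$. The span of the elements of $M(\pi)$ of degree at most $x'$ is a \emph{cut of $\pi$ at $x$}.
\end{definition}

A cut $V$ is $0$, $\F(X)^a$ or an $\eta$-obstruction. It contains every element of $M(\pi)$ of degree at most $x$, and all degrees of $M(\pi)\cap V$ are at most $x+a\eta n$.

\subsection{Algorithmic tools}

Roots of univariate polynomials over a finite field can be found deterministically in time polynomial in the degree and $\log|\F|$, by the factorization algorithm of~\cite{OpenAI26} and Berlekamp's reduction~\cite{Ber70}. When the characteristic is $n^{O(1)}$, Berlekamp's algorithm alone suffices. We also use linear programming and the following three lemmas.

\begin{lemma}[Deterministic rounding, by conditional probabilities~\cite{Rag88}]\label{lem:round}
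Given rational probability distributions $x_1,\dots,x_n$ on $\cT$, and $m$ functions $\phi:[n]\times\cT\to\{0,\dots,a\}$, one can find in polynomial time a map $\pi:[n]\to\cT$ such that $x_i(\pi(i))>0$ for all $i$ and, for each $\phi$,
\[
\Bigl|\sum_i\phi(i,\pi(i))-\sum_{i,t}x_i(t)\phi(i,t)\Bigr|=O\bigl(a\sqrt{n\log(2m)}\bigr).
\]
\end{lemma}

\begin{lemma}[Gabizon--Raz~\cite{GR08}]\label{lem:GR}
For a $t$-dimensional subspace of $\F^m$, the matrix $(\beta^{ij})_{i\in[t],j\in[m]}$ is injective on it for all but at most $mt^2$ values of $\beta\in\F$.
\end{lemma}

The last lemma follows an argument of Wooley~\cite{Woo96}. A common zero of $m$ polynomials in $m$ variables is \emph{nonsingular} if their Jacobian matrix is invertible there.

\begin{lemma}[Nonsingular solutions]\label{lem:solve}
Polynomials $G_1,\dots,G_m\in\F[z_1,\dots,z_m]$ of degree at most $D\ge2$ have $D^{O_m(1)}$ nonsingular common zeros in $\F^m$. If $\F$ is finite, these can be found in time $(D\log|\F|)^{O_m(1)}$.
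\end{lemma}
\begin{proof}
Fix $j$ and put $t=(mD+1)^m+1$. The $t^{m+1}$ products $G_1^{\mu_1}\cdots G_m^{\mu_m}z_j^u$ with all exponents less than $t$ lie in a space of dimension at most $(t(mD+1))^m<t^{m+1}$. Linear algebra therefore gives a nontrivial relation $\sum_\mu G^\mu\Phi_\mu(z_j)=0$. Choose $\mu$ of least total degree with $\Phi_\mu\ne0$. At a nonsingular zero $z^*$, the $G_i$ are formal local coordinates. Expanding the relation in these coordinates and taking the coefficient of $G^\mu$ gives $\Phi_\mu(z_j^*)=0$. So each coordinate of $z^*$ is one of fewer than $t$ roots of a known polynomial.
\end{proof}

\section{Main theorem and consequences}\label{sec:main}

\subsection{List decoding and list recovery}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $a=L+1$. The labels are the subsets $T\subseteq[a]$, with $\bot=\emptyset$, and $W_T$ consists of the vectors that are constant on $T$. The forbidden subspaces are the $W_T$ with $|T|=2$.

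A word $y$ and distinct messages $f_1,\dots,f_a$ give the profile $\pi(i)=\{j:f_j(\alpha_i)=y_i\}$ with witness $(f_1,\dots,f_a)$. Conversely, suppose a profile has a witness. Let $y_i$ be the common value of $f_j(\alpha_i)$ for $j\in\pi(i)$, or any value if $\pi(i)=\emptyset$. Then $f_j$ agrees with $y$ in at least $\sum_{T\ni j}\nu(\pi)_T$ positions. This sum changes by at most $\eps n$ when the type moves by $\eps n$ in $\ell_1$. So we run Theorem~\ref{thm:local} and return the best output.
\end{proof}

\begin{corollary}
Theorem~\ref{thm:main} also holds for average-radius list decoding, for list recovery with input lists of fixed size $\ell$, and for $m$-fold interleaved RS codes with $m$ fixed.
\end{corollary}
\begin{proof}
For the average radius, use the same system and average over $j$. For list recovery, a label is a family of at most $\ell$ disjoint subsets of $[a]$, and its subspace consists of the vectors constant on each of them. For interleaving, tensor all subspaces with $\F^m$.
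\end{proof}

\subsection{Line decoding}

Following~\cite{GG25}, a code is \emph{$(\delta,a,b)$-line-decodable} if, whenever $z_1,\dots,z_a\in\F$ are distinct and each codeword $c_j$ is $\delta$-close to $u_0+z_ju_1$, there are codewords $c,c'$ with $c_j=c+z_jc'$ for at least $b$ indices $j$. Together with list decodability, this property yields proximity gaps and mutual correlated agreement~\cite{GG25}.

\begin{corollary}
Fix $a\ge b\ge3$ and $0<\eps<1$. Given an RS code in characteristic at least $\eps n$, one can determine to within $\eps$ the least $\delta$ for which it is not $(\delta,a,b)$-line-decodable, deterministically in time $|\F|^{O_{a,\eps}(1)}$.
\end{corollary}
\begin{proof}
Try all distinct $z_1,\dots,z_a$. For $T\subseteq[a]$, let $W_T$ consist of the vectors whose coordinates $j\in T$ are an affine function of $z_j$. Forbid the $W_T$ with $|T|=b$. Violations correspond to profiles with a witness, as in the proof of Theorem~\ref{thm:main}.
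\end{proof}

\subsection{Puncturing an arbitrary domain}

The partition argument below is standard; compare~\cite{CZ25,LMS25}.

\begin{proof}[Proof of Theorem~\ref{thm:puncture}]
Put $\eta=\eps/(3L)$ and $K=2^{L+1}$, and let $\Gamma=\lceil2KL/\eta\rceil$. For $1\le\ell\le L$, use the system of locality $\ell$ with labels $T\subseteq\{0,\dots,\ell\}$ and
\[
W_T=\{u\in\F^\ell:u_j=u_{j'}\text{ for all }j,j'\in T\},\qquad u_0:=0.
\]
Apply Theorem~\ref{thm:enum} to the $\Gamma n$ points with parameter $\eta/\Gamma$, so that the gap is $\eta n$. Keep the subspaces of degree at most $Ln$, and add the spaces $\F(X)^\ell$.

Call a point $\alpha$ \emph{special} for $V$ if, for some $T$, the dimension of $(V(\alpha)+W_T)/W_T$ is smaller than the rank of $V$ modulo $W_T\otimes\F(X)$. For each $T$, such points are roots of a nonzero minor of degree at most $\deg V$. So $V$ has at most $KLn$ special points. Apply Lemma~\ref{lem:round}, keeping each point with probability $1/\Gamma$, and then add or remove $o(n)$ points. We obtain exactly $n$ points, of which at most $\eta n$ are special for any one $V$.

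Suppose that distinct messages $f_0,\dots,f_L$ and a word $y$ violate the claim. Let $T_i$ be the set of $j$ with $f_j(\alpha_i)=y_i$, and put
\[
\ex(I)=\sum_i\max(|T_i\cap I|-1,0),\qquad w=k+\eps n.
\]
The total agreement is at least $n+Lw$, so $\ex(\{0,\dots,L\})\ge Lw$. Take a minimal $I$ with $|I|\ge2$ and $\ex(I)\ge(|I|-1)w$, and relabel it as $\{0,\dots,\ell\}$. Let $\pi$ be the profile equal to $T_i\cap I$ on the selected points and to $\emptyset$ elsewhere. Let $V$ be a cut of $\pi$ at $k$, with gap $\eta n$. It contains $(f_j-f_0)_{j\in[\ell]}$, so its dimension $r$ is positive. Also $\deg V\le\Delta_\pi(V)\le Ln$, so $V$ is one of our subspaces, and
\[
\Delta_\pi(V)\le r(k+L\eta n).
\]

Let $\lambda_0=0$ and let $\lambda_1,\dots,\lambda_\ell$ be the coordinate functionals on $V$. Choose a complete flag $0=F_0\subset\dots\subset F_r$ in the dual of $V$, with each $F_s$ spanned by some of the $\lambda_j$. Partition $I$ into nonempty classes $I_0,\dots,I_r$ according to the first $F_s$ containing $\lambda_j$. Functionals from distinct classes are affinely independent. Hence the rank of $V$ modulo $W_T\otimes\F(X)$ is at least the number of classes that $T$ meets, minus one. Summing over the selected points and using the minimality of $I$, these ranks add up to at least
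\[
\ex(I)-\sum_{s=0}^r\ex(I_s)\ge\ell w-(\ell-r)w=rw.
\]
By~\eqref{eq:Delta}, $\Delta_\pi(V)\ge rw-L\eta n$. Thus $r\eps\le(r+1)L\eta$, a contradiction.
\end{proof}

\section{From obstructions to witnesses}\label{sec:witness}

We prove Theorem~\ref{thm:local} assuming Theorem~\ref{thm:enum}. We may take $\eps$ rational. Put
\[
\zeta=\frac{\eps}{4(a+1)},\qquad
\eta=\frac{\zeta}{2a(a+1)(a+3)},\qquad
\Theta=(a+1)\eta n.
\]
Let $\cV$ consist of $0$, $\F(X)^a$ and the subspaces computed by Theorem~\ref{thm:enum}. Then $\cV$ contains every cut of every profile.

\subsection{Relaxing a profile}

\begin{lemma}[Relaxation]\label{lem:relax}
Let $f$ be a witness for $\pi$. There are $V_1\subseteq V_2$ in $\cV$, and a profile $\pi^\circ$ obtained from $\pi$ by changing at most $(a+1)\lceil\zeta n\rceil$ labels to $\bot$, such that:
\begin{enumerate}[label=(\roman*)]
\item $f\in V_2$;
\item $V_2(\alpha_i)\subseteq W_{\pi^\circ(i)}+V_1(\alpha_i)$ for every $i$;
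\item all degrees of $M(\pi^\circ)\cap V_1$ are at most $k-2\Theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $x_j=k-(a+3-j)\Theta$ and $\pi_0=\pi$. At step $j\le a$, let $V_1$ and $V_2$ be cuts of $\pi_j$ at $x_j$ and at $k$. The degrees of $M(\pi_j)\cap V_1$ are less than $x_{j+1}\le k-2\Theta$, so $V_1\subseteq V_2$. Since $M(\pi)\subseteq M(\pi_j)$, we have $f\in V_2$. Call $i$ \emph{bad} if $V_2(\alpha_i)\not\subseteq W_{\pi_j(i)}+V_1(\alpha_i)$.

If at most $\zeta n$ positions are bad, change their labels to $\bot$ and stop. Enlarging a module does not increase its degrees, so (i)--(iii) hold. Otherwise change $\lceil\zeta n\rceil$ bad labels to $\bot$, and call the result $\pi_{j+1}$.

We claim that in the second case the elements of $M(\pi_{j+1})$ of degree at most $x_{j+1}$ span a space strictly larger than $V_1$. Their span contains $V_1$. Suppose it equals $V_1$, and let $t=\dim V_2-\dim V_1$. By~\eqref{eq:Delta}, each changed label lowers $\Delta(V_2)-\Delta(V_1)$ by at least one. The two parts of Lemma~\ref{lem:compare} give
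\[
tx_{j+1}\le\Delta_{\pi_{j+1}}(V_2)-\Delta_{\pi_{j+1}}(V_1)
\le\Delta_{\pi_j}(V_2)-\Delta_{\pi_j}(V_1)-\zeta n
\le t(k+\Theta)-\zeta n.
\]
Thus $\zeta n\le a(a+3)\Theta=\zeta n/2$, a contradiction.

So $\dim V_1\ge j$ at step $j$. If step $a$ is reached, $V_1$ is the whole space and no position is bad.
\end{proof}

\subsection{The linear program}

For probability distributions $x=(x_1,\dots,x_n)$ on $\cT$, define $\Delta_x(V)$ by averaging the $i$th term of~\eqref{eq:Delta} over a label drawn from $x_i$. For each pair $V_1\subseteq V_2$ in $\cV$ and each type $\nu$, consider the following linear constraints on $x$.
\begin{enumerate}[label=(\alph*)]
\item $\sum_ix_i(t)=\nu_t$ for every label $t$.
\item $x_i(t)=0$ unless $V_2(\alpha_i)\subseteq W_t+V_1(\alpha_i)$.
\item For every $V^*\in\cV$, writing $V'=V_1\cap V^*$,
\[
\Delta_x(V_1)-\Delta_x(V')\le(\dim V_1-\dim V')(k-2\Theta).
\]
\end{enumerate}
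There are polynomially many such programs, each of polynomial size.

When a program is feasible, round a solution by Lemma~\ref{lem:round}. The resulting profile $\pi'$ satisfies (b) exactly, and (a) and (c) up to an additive $O(\sqrt{n\log n})$. Compute $M(\pi')_{<k}$ by linear algebra. If it lies in no $U\otimes\F(X)$ with $U\in\cU$, then it contains a witness, because $|\F|\ge n>|\cU|$. One is found by avoiding the forbidden subspaces one at a time. Output $\pi'$ with this witness.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $\pi$ have a witness $f$, and take $V_1,V_2,\pi^\circ$ from Lemma~\ref{lem:relax}. By Lemma~\ref{lem:compare}(i), the profile $\pi^\circ$ is feasible for the program $(V_1,V_2,\nu(\pi^\circ))$. Let $\pi'$ be the profile that the algorithm obtains from this program. Then
\[
\|\nu(\pi)-\nu(\pi')\|_1\le2(a+1)\lceil\zeta n\rceil+o(n)\le\eps n.
\]
Let $V^\sharp$ be the span of $M(\pi')_{<k}$. It suffices to show that $f\in V^\sharp$, since then $V^\sharp$ lies in no forbidden subspace.

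First, $V_1\subseteq V^\sharp$. Let $V^*\in\cV$ be a cut of $\pi'$ at $k-\Theta$. Its degrees are at most $k-\eta n$, so $V^*\subseteq V^\sharp$. Put $V'=V_1\cap V^*$ and $t=\dim V_1-\dim V'$. Lemma~\ref{lem:compare}(ii) and (c) give
\[
t(k-\Theta)\le\Delta_{\pi'}(V_1)-\Delta_{\pi'}(V')\le t(k-2\Theta)+o(n).
\]
Hence $t=0$ and $V_1\subseteq V^*$.

Next, consider the evaluation map
\[
(\bar V^\sharp)_{<k}\longrightarrow\bigoplus_{i=1}^n\frac{V^\sharp(\alpha_i)+W_{\pi'(i)}}{W_{\pi'(i)}}.
\]
Its kernel is $(M(\pi')\cap V^\sharp)_{<k}$. All degrees of $M(\pi')\cap V^\sharp$, and hence of $\bar V^\sharp$, are less than $k$. By~\eqref{eq:dim} the image has dimension $\Delta_{\pi'}(V^\sharp)-\deg V^\sharp$, so by~\eqref{eq:Delta} the map is onto.

By (b), $f(\alpha_i)\in V_2(\alpha_i)\subseteq W_{\pi'(i)}+V^\sharp(\alpha_i)$ for every $i$. So there is a $g\in(\bar V^\sharp)_{<k}$ with $f-g\in M(\pi')$. As $f-g$ has degree less than $k$, it lies in $V^\sharp$, and so does $f$.
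\end{proof}

\section{One differential equation for all obstructions}\label{sec:ode}

This section holds in every characteristic. Write $f^{[s]}$ for the $s$th Hasse derivative. For a polynomial $Q$ in $X$ and variables $Y_{j,s}$, and a vector $q$ of rational functions, $Q[q]$ denotes the result of substituting $Y_{j,s}=q_j^{[s]}$. We call $j$ the \emph{color} of $Y_{j,s}$.

\subsection{Interpolation}

A \emph{local condition} is a pair $(B,e)$ with $B\in\mathrm{GL}_N(\F)$ and $e\in\{0,\dots,a\}^N$. Put $|e|=\sum_je_j$. A polynomial vector $q$ \emph{satisfies} $(B,e)$ at $\alpha$ if $(X-\alpha)^{e_j}$ divides $(Bq)_j$ for every $j$.

The next proposition is a vector form of the interpolation in~\cite{BCPZZ26}, as in~\cite{YZ26}. The concentration estimate in its proof is also familiar from Demailly's work on jet differentials~\cite{Dem11}.

\begin{proposition}[Interpolation]\label{prop:interp}
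For all $N,a,K\ge1$ and $0<\eta<1$ there are constants $b,w$ with the following property. Given distinct $\alpha_1,\dots,\alpha_n\in\F$ and a set $\mathcal C$ of at most $K$ local conditions, linear algebra of size $O(n)$ produces a nonzero
\[
Q\in\F[X][Y_{j,s}:j\in[N],\ 0\le s\le b],\qquad\deg_YQ\le w,\quad\deg_XQ\le wn,
\]
such that $Q[q]=0$ for every polynomial vector $q$, over any extension of $\F$, of the following kind. At each $\alpha_i$ it satisfies some $(B_i,e_i)\in\mathcal C$, and there are $\delta_j\ge\max(\deg q_j,0)$ with
\[
\sum_j\delta_j\le\sum_i|e_i|-\eta n.
\]
\end{proposition}
\begin{proof}
Put $\gamma=\eta/(2Na+3)$ and $\theta=\gamma/(4KNa)$. Give $Y_{j,s}$ weight $s+1$, and let $h$ be the number of monomials of weight at most $w$. Only these monomials are considered below. Put
\[
m=N(b+1),\qquad H=\sum_{s=0}^b\frac1{s+1},\qquad D=\frac{wH}{m+1}.
\]
A monomial is \emph{balanced} if its degree in each color lies in $[(1-\gamma)D,(1+\gamma)D]$. It is \emph{light} if its weight is at most $w-\gamma D$.

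\paragraph{Counting monomials.}
Fix $b$ and let $w\to\infty$. Multiply the exponent of $Y_{j,s}$ by $(s+1)/w$ to get $u_{j,s}$. The vectors $u$ equidistribute in the simplex $\{u\ge0:\sum u_{j,s}\le1\}$ of dimension $m$. For uniform $u$, each coordinate has mean $1/(m+1)$ and variance at most $1/(m+1)^2$, and distinct coordinates are negatively correlated. So $\sum_su_{j,s}/(s+1)$ has mean $H/(m+1)$ and variance at most $2/(m+1)^2$. By Chebyshev's inequality, the limiting fraction of unbalanced monomials is at most $2N/(\gamma H)^2$. The limiting fraction of light monomials is
\[
\Bigl(1-\frac{\gamma H}{m+1}\Bigr)^m\le e^{-\gamma H/2}.
\]
Both tend to zero with $b$. Choose $b$ and then $w$ so that $D\ge1$ and the numbers of unbalanced and of light monomials add up to at most $\theta h$.

\paragraph{The linear system.}
Let $Q$ be a combination of balanced monomials with coefficients in $\F[X]$ of degree at most $\gamma Dn$. There are more than $\gamma Dnh/2$ unknowns. For each $\alpha_i$ and each $(B,e)\in\mathcal C$, put $T=X-\alpha_i$ and substitute
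\begin{equation}\label{eq:subst}
(Y_{j,s})_j=B^{-1}(\tilde Y_{j,s})_j,\qquad
\tilde Y_{j,s}=\sum_{t=0}^{\min(e_j,s)}\binom{e_j}{t}T^{e_j-t}Z_{j,s-t}.
\end{equation}
Require the result to vanish modulo $T^\mu$, where
\[
\mu=\max\bigl(0,\lceil(1-\gamma)D|e|-\gamma D\rceil\bigr)\le2NaD.
\]

The first substitution preserves weights. Give $Z_{j,s}$ weight $s+1$, and consider a monomial in $\tilde Y$ of degree $\ell_j$ in color $j$. In any term of its image that carries $T^u$, the weight has dropped by $\sum_je_j\ell_j-u$. If the monomial is balanced and $u<\mu$, this drop exceeds $\gamma D$, so the term is light. Modulo $T^\mu$, the image of $Q$ therefore lies in the $\F[T]/(T^\mu)$-module generated by the light monomials in $Z$ and the images of the unbalanced monomials in $\tilde Y$. This module has dimension at most $\mu\theta h$. In total we impose at most $nK\cdot2NaD\theta h=\gamma Dnh/2$ independent linear conditions, so a nonzero $Q$ exists.

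\paragraph{Vanishing.}
Let $q$ be as in the statement, and put $\Sigma=\sum_i|e_i|\le Nan$. At $\alpha_i$, write $(B_iq)_j=T^{e_{i,j}}z_j$. By the Leibniz rule, \eqref{eq:subst} holds with $Y_{j,s}=q_j^{[s]}$ and $Z_{j,s}=z_j^{[s]}$. So $Q[q]$ has at least $(1-\gamma)D\Sigma-\gamma Dn$ zeros, counted with multiplicity. Its degree is at most $\gamma Dn+(1+\gamma)D(\Sigma-\eta n)$. The first quantity exceeds the second by at least $Dn(\eta-2\gamma Na-2\gamma)>0$, so $Q[q]=0$.
\end{proof}

\subsection{An equation for the Pl\"ucker ratios}

For each label $t$, choose $B_t\in\mathrm{GL}_a(\F)$ mapping $W_t$ to a coordinate subspace. Then $g(\alpha)\in W_t$ is a local condition $(B_t,\epsilon_t)$ with $\epsilon_t\in\{0,1\}^a$. For $1\le u<a$, its $u$th exterior power is the local condition with matrix $\bigwedge^uB_t$ and exponents $\sum_{j\in J}\epsilon_{t,j}$, indexed by the $u$-subsets $J$ of $[a]$.

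\begin{lemma}[Exterior powers]\label{lem:wedge}
Let $g_1,\dots,g_a$ be a reduced basis of $M(\pi)$, with degrees $d_j$. Let $M^{(u)}$ be the module of vectors that satisfy, at each $\alpha_i$, the $u$th exterior power $(B_i,e_i)$ of the condition of $\pi(i)$. Then the wedge products $g_J$ with $|J|=u$ form a reduced basis of $M^{(u)}$, with degrees $d_J=\sum_{j\in J}d_j$. Moreover $\sum_Jd_J=\sum_i|e_i|$.
\end{lemma}
\begin{proof}
The $g_J$ lie in $M^{(u)}$ by expansion of minors. The wedge products of the leading coefficient vectors of the $g_j$ are linearly independent, so the $g_J$ are a reduced basis of a submodule, with degrees $d_J$. Both $\sum_Jd_J$ and $d(M^{(u)})=\sum_i|e_i|$ equal $\binom{a-1}{u-1}\sum_i\codim W_{\pi(i)}$. So the submodule is all of $M^{(u)}$.
\end{proof}

The \emph{Pl\"ucker vector} $v=(v_I)$ of a subspace $V$ is the wedge product of a basis of $\bar V$. Its entries have no common factor, and $\deg v=\deg V$.

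\begin{theorem}[A universal equation]\label{thm:ode}
Given the points and the system, one can compute in polynomial time a nonzero $P\in\F[X,H_0,\dots,H_b]$, with $b=O(1)$, $\deg_HP=O(1)$ and $\deg_XP=O(n)$, such that
\[
P[v_I/v_J]=0
\]
for the Pl\"ucker vector $v$ of every $\eta$-obstruction and all $I\ne J$ with $v_J\ne0$. Here $P[h]$ is obtained by substituting $H_s=h^{[s]}$.
\end{theorem}
\begin{proof}
Fix $1\le r<a$ and put $N=\binom ar$. Let $Q$ be given by Proposition~\ref{prop:interp}, with gap $\eta/2$, for the $(a-r)$th exterior powers of the conditions of all labels. Let $V$ be an $\eta$-obstruction of dimension $r$ for a profile $\pi$, and put
\[
\cK=\Bigl\{q\in\textstyle\bigwedge^{a-r}\F(X)^a:v\wedge q=0\Bigr\}.
\]

\paragraph{$Q$ vanishes on $\cK$.}
The hyperplane $\cK$ is spanned by the $g_J$ with $J\ne J_0=\{r+1,\dots,a\}$. These have degree at most $d_{J_0}-\eta n$. Take a basis $q_1,\dots,q_N$ of $M^{(a-r)}$ as in Lemma~\ref{lem:popov}, and let $q_{j_0}$ be its vector of largest degree $d_{J_0}$. The other $N-1$ vectors form a basis of $\cK$. Their $j$th coordinates have degree at most $\deg q_j$ for $j\ne j_0$, and at most $d_{J_0}-\eta n$ for $j=j_0$. By Lemma~\ref{lem:wedge}, these bounds add up to $\sum_i|e_i|-\eta n$. Since $Nb\le\eta n/2$, Proposition~\ref{prop:interp} gives
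\[
Q\Bigl[\sum_{\ell\ne j_0}c_\ell q_\ell\Bigr]=0
\]
for all polynomials $c_\ell$ of degree at most $b$, over any extension of $\F$.

Call a polynomial of degree $b$ \emph{generic} if its coefficients are new indeterminates. The derivatives $c^{[0]},\dots,c^{[b]}$ of a generic $c$ are a unitriangular transform of its coefficients, so they are algebraically independent over $\F(X)$. By the Leibniz rule, the left side above is a polynomial over $\F(X)$ in the $c_\ell^{[s]}$. Taking the $c_\ell$ generic shows that this polynomial is zero. Hence $Q[q]=0$ for all $q\in\cK$, and this remains true after any extension of $\F$.

\paragraph{Isolating one ratio.}
Index the coordinates of $q$ by complementary sets and adjust their signs, so that $\cK=\{q:\sum_Iv_Iq_I=0\}$. Fix $I\ne J$ with $v_J\ne0$, and put $h_{I'}=v_{I'}/v_J$. Take independent generic polynomials $u_{I'}$ for $I'\ne J$ and one more indeterminate $\lambda$. The vector given by
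\[
q_I=u_I,\qquad q_{I'}=\lambda u_{I'}\ \ (I'\ne I,J),\qquad
q_J=-h_Iu_I-\lambda\sum_{I'\ne I,J}h_{I'}u_{I'}
\]
lies in $\cK$. Grade $Q$ by its degree in the colors other than $I$ and $J$, and let $Q_\kappa$ be its nonzero part of least degree $\kappa$. Define $\tilde Q(X,H,U)$ from $Q_\kappa$ by substituting
\[
Y_{I',s}=U_{I',s}\ \ (I'\ne J),\qquad Y_{J,s}=-\sum_{t=0}^sH_tU_{I,s-t}.
\]
This substitution is invertible once $U_{I,0}$ is inverted, so $\tilde Q\ne0$. The coefficient of $\lambda^\kappa$ in $Q[q]=0$ is $\tilde Q$ evaluated at $H_s=h_I^{[s]}$ and $U_{I',s}=u_{I'}^{[s]}$. The latter are algebraically independent. So every coefficient of $\tilde Q$, viewed as a polynomial in $U$, vanishes at $h_I$. Choose a nonzero coefficient. It depends only on $Q$, $I$ and $J$, and not on $V$. Let $P$ be the product of these coefficients over all $r,I,J$.
\end{proof}

\section{Listing the obstructions}\label{sec:enum}

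We prove Theorem~\ref{thm:enum}. Let $P$ be as in Theorem~\ref{thm:ode}. As $n$ is large, the characteristic is zero or exceeds both $b$ and $\deg_HP$. If $|\F|<n^4$, pass to an extension of degree four, found by exhaustive search. Reduced bases stay reduced, so obstructions remain obstructions. At the end we discard subspaces not defined over the original field.

Fix an $\eta$-obstruction $V$ of dimension $r$, for a profile $\pi$. Let $v$ be its Pl\"ucker vector, $N=\binom ar$ and $\delta=\deg v\le an$. We make a sequence of choices depending on $V$. There are $n^{O(1)}$ possibilities for them in total, and the algorithm tries all. The first choices are $r$, $\delta$ and an index $J$ with $v_J\ne0$. Put $h_I=v_I/v_J$ for $I\ne J$.

\subsection{A constant number of parameters}

This step is the power-series method of Kopparty~\cite{Kop15}, with the initial values left as variables. Put $P_0=P$. If $P_t$ involves some $H_s$, let $s_t$ be the largest such $s$ and put $P_{t+1}=\partial P_t/\partial H_{s_t}\ne0$. After $O(1)$ steps we reach a nonzero polynomial in $X$ alone. So for each $I\ne J$ we can choose $t_I$ with
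\[
P_{t_I}[h_I]=0,\qquad P_{t_I+1}[h_I]\ne0.
\]
Each $P_{t_I+1}[h_I]$ has $O(n)$ zeros, and has poles only at zeros of $v_J$. From a fixed set of $n^2$ field elements, choose $x_0$ that is a zero of none of them and of $v_J$. Put $T=X-x_0$ and $E=2an+1$, and expand $h_I=\sum_uh_{I,u}T^u$.

Fix $I$, write $s=s_{t_I}$, and put $\sigma_I=P_{t_I+1}(x_0,h_{I,0},\dots,h_{I,s})\ne0$. For $u>s$, the coefficient of $T^{u-s}$ in $P_{t_I}[h_I]=0$ reads
\begin{equation}\label{eq:rec}
\binom us\sigma_Ih_{I,u}+F_u(h_{I,0},\dots,h_{I,u-1})=0.
\end{equation}
Here $F_u$ is a known linear combination of products $h_{I,u_1}\cdots h_{I,u_j}$ with $j\le e:=\deg_HP$, all $u_i<u$, and $\sum_i\max(u_i-s,0)\le u-s$.

As \emph{parameters} take, for each $I$, the element $\omega_I=1/\sigma_I$ and the coefficients $h_{I,u}$ with $u<E$ for which $u\le s$ or $\binom us=0$ in $\F$. In characteristic $p$, the binomial coefficient vanishes exactly when $u\bmod p<s$. Since $E/p=O(1)$, the number $m$ of parameters is $O(1)$. Let $z^*\in\F^m$ be their vector of values, and let $z$ be a vector of $m$ variables.

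Solving~\eqref{eq:rec} recursively, with $\omega_I$ in place of $1/\sigma_I$, gives polynomials $\mathsf h_{I,u}(z)$ with $\mathsf h_{I,u}(z^*)=h_{I,u}$ for all $u<E$. They depend only on the choices made so far. For $u>s$ we have
\[
\deg\mathsf h_{I,u}\le(e+1)(2(u-s)-1).
\]
Indeed, in a product occurring in $F_u$, the factors with $u_i\le s$ contribute at most $e$. By induction the other factors contribute at most $(e+1)(2(u-s)-2)$, because either there are at least two of them, or there is at most one and it has $u_i<u$. The factor $\omega_I$ contributes one more. So these polynomials have degree $O(n)$ and are computable in polynomial time. Put $\mathsf h_I=\sum_{u<E}\mathsf h_{I,u}T^u$.

\subsection{Recovering the Pl\"ucker vector}

Consider the linear system
\begin{equation}\label{eq:pade}
g_I\equiv\mathsf h_I(z)\,g_J\pmod{T^E}\qquad(I\ne J)
\end{equation}
in an unknown $g\in\F[X]^N$ of degree at most $\delta$. Write it as $\mathcal A(z)g=0$, where $\mathcal A$ has $\tau=N(\delta+1)$ columns and $O(n)$ rows. At $z=z^*$, a solution satisfies $g_Iv_J=v_Ig_J$, because both sides have degree less than $E$. The entries of $v$ have no common factor and $\deg v=\delta$, so $g$ is a constant multiple of $v$. Thus $\mathcal A(z^*)$ has rank $\tau-1$.

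By Lemma~\ref{lem:GR}, we can choose $\beta$ from a fixed set of $n^4$ elements so that $(\beta^{ij})\mathcal A(z^*)$, with $i\in[\tau-1]$, still has rank $\tau-1$. Let $\mathsf v(z)$ be the vector of signed maximal minors of $(\beta^{ij})\mathcal A(z)$, read as an element of $\F[z][X]^N$. It has degree at most $\delta$ in $X$ and $O(n^2)$ in $z$. It is computable in polynomial time, and
\[
\mathsf v(z^*)=\lambda v\quad\text{for some }\lambda\in\F\setminus\{0\}.
\]

\subsection{Rigidity}

Let $\cE$ be the following family of $O(n)$ polynomials in $z$, each of degree $O(n^2)$.
\begin{enumerate}[label=(E\arabic*),leftmargin=3em]
\item $\omega_I\sigma_I-1$ for $I\ne J$, where $\sigma_I$ is read as a polynomial in the parameters.
\item The entries of $\mathcal A(z)\mathsf v(z)$.
\item For all $i\in[n]$, all labels $t$, all $r$-subsets $I$ and all $0\le u<a$, the coefficient of $(X-\alpha_i)^u$ in $\bigl((\bigwedge^rB_t)\mathsf v(z)\bigr)_I$.
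\end{enumerate}
The family depends only on the choices, and not otherwise on $V$ or $\pi$. The polynomials in (E1) and (E2) vanish at $z^*$. Which polynomials in (E3) vanish there depends on $V$.

\begin{lemma}[Rigidity]\label{lem:rigid}
The point $z^*$ is a nonsingular common zero of some $m$ members of $\cE$.
\end{lemma}
\begin{proof}
Let $\dot z\in\F^m$ be annihilated by the gradient at $z^*$ of every member of $\cE$ that vanishes at $z^*$. It suffices to show that $\dot z=0$. Let $\dot v$ and $\dot h_I$ be the derivatives of $\mathsf v$ and $\mathsf h_I$ at $z^*$ in the direction $\dot z$. Then $\deg\dot v\le\delta$.

Let $g_1,\dots,g_a$ be a reduced basis of $M(\pi)$, sorted by degree, and write $g_1\wedge\dots\wedge g_r=\psi v$ with $\psi\in\F[X]$. For $B=\bigwedge^rB_{\pi(i)}$, the equations (E3) give
\[
\ord_{\alpha_i}(B\dot v)_I\ge\min\bigl(a,\ord_{\alpha_i}(Bv)_I\bigr)\qquad\text{for all }I.
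\]
The exponents in the local conditions defining $M^{(r)}$ are at most $a$, and $\psi v$ satisfies these conditions. Hence so does $\psi\dot v$. Its degree is at most $\deg(\psi v)=d_1+\dots+d_r$. By Lemma~\ref{lem:wedge} and $d_{r+1}>d_r$, every other vector in the reduced basis of $M^{(r)}$ has larger degree. So $\dot v$ is a constant multiple of $v$.

Now differentiate (E2), that is, the congruences~\eqref{eq:pade} for $g=\mathsf v(z)$:
\[
\dot v_I-h_I\dot v_J\equiv\lambda\dot h_Iv_J\pmod{T^E}.
\]
The left side is zero, since $\dot v$ is proportional to $v$. As $v_J(x_0)\ne0$, we get $\dot h_I=0$. So $\dot z$ vanishes in every coordinate that is a Taylor coefficient. Then (E1) shows that it vanishes in the coordinates $\omega_I$ as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:enum}]
Try all $n^{O(1)}$ choices of $r,\delta,J,(t_I),x_0,\beta$. For each, construct $\mathsf v$ and $\cE$. For each of the $n^{O(1)}$ subsets of $\cE$ of size $m$, find the nonsingular common zeros by Lemma~\ref{lem:solve}. For each zero $z$, output the subspace
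\[
\{g\in\F(X)^a:g\wedge\mathsf v(z)=0\}
\]
if it has dimension $r$. By Lemma~\ref{lem:rigid}, every $\eta$-obstruction is among the outputs. There are $n^{O(1)}$ outputs over any field. Over a finite field, every step takes time $(n\log|\F|)^{O(1)}$.
\end{proof}

\begin{thebibliography}{BCPZZ26}\small

\bibitem[ABF26]{ABF26} G.~Arnon, D.~Boneh and G.~Fenzi. Open problems in list decoding and correlated agreement. Preprint, 2026.

\bibitem[AGG26a]{AGG26a} O.~Alrabiah, R.~Goyal and V.~Guruswami. Explicit Reed--Solomon subspace designs: optimal list and line decoding. arXiv preprint, October 2026.

\bibitem[AGG26b]{AGG26b} O.~Alrabiah, R.~Goyal and V.~Guruswami. Combinatorial limitations of list-decoding Reed--Solomon codes. arXiv:2611.07607.

\bibitem[AGL24]{AGL24} O.~Alrabiah, V.~Guruswami and R.~Li. Randomly punctured Reed--Solomon codes achieve list-decoding capacity over linear-sized fields. STOC 2024.

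\bibitem[BCPZZ26]{BCPZZ26} J.~Brakensiek, Y.~Chen, A.~Putterman, Z.~Zhang and K.~Z.~Zheng. Algorithmic list decoding of Reed--Solomon codes up to capacity. arXiv:2609.08005.

\bibitem[Ber70]{Ber70} E.~R.~Berlekamp. Factoring polynomials over large finite fields. \emph{Math. Comp.} 24, 1970.

\bibitem[BGM23]{BGM23} J.~Brakensiek, S.~Gopi and V.~Makam. Generic Reed--Solomon codes achieve list-decoding capacity. STOC 2023.

\bibitem[CGG+26]{CGG26} A.~Chatterjee, S.~Ghosh, Z.~Guo, R.~Gurjar, R.~Raj and Z.~Zhang. Deterministic constructions of Reed--Solomon codes beyond the Johnson bound. arXiv:2610.31922.

\bibitem[CZ25]{CZ25} Y.~Chen and Z.~Zhang. Explicit folded Reed--Solomon and multiplicity codes achieve relaxed generalized Singleton bounds. STOC 2025.

\bibitem[Dem11]{Dem11} J.-P.~Demailly. Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture. \emph{Pure Appl. Math. Q.} 7, 2011.

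\bibitem[DMS03]{DMS03} I.~Dumer, D.~Micciancio and M.~Sudan. Hardness of approximating the minimum distance of a linear code. \emph{IEEE Trans. Inform. Theory} 49, 2003.

\bibitem[GG25]{GG25} R.~Goyal and V.~Guruswami. Optimal proximity gaps for subspace-design codes and (random) Reed--Solomon codes. Preprint, 2025.

\bibitem[GR08]{GR08} A.~Gabizon and R.~Raz. Deterministic extractors for affine sources over large fields. \emph{Combinatorica} 28, 2008.

\bibitem[GZ23]{GZ23} Z.~Guo and Z.~Zhang. Randomly punctured Reed--Solomon codes achieve the list decoding capacity over polynomial-size alphabets. FOCS 2023.

\bibitem[HKS26]{HKS26} P.~Harsha, M.~Kumar and R.~Saptharishi. Reed--Solomon codes at capacity: algorithmic list-decoding and proximity gaps. arXiv:2610.08610.

\bibitem[Jer26]{Jer26} F.~G.~Jeronimo. Algorithmic list decoding at capacity and optimal proximity gaps for Reed--Solomon codes. arXiv:2609.05870.

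\bibitem[Kai80]{Kai80} T.~Kailath. \emph{Linear Systems}. Prentice-Hall, 1980.

\bibitem[Kop15]{Kop15} S.~Kopparty. List-decoding multiplicity codes. \emph{Theory of Computing} 11, 2015.

\bibitem[LMS25]{LMS25} M.~Levi, J.~Mosheiff and N.~Shagrithaya. Random Reed--Solomon codes and random linear codes are locally equivalent. FOCS 2025.

\bibitem[MS03]{MS03} T.~Mulders and A.~Storjohann. On lattice reduction for polynomial matrices. \emph{J. Symbolic Comput.} 35, 2003.

\bibitem[Ope26]{OpenAI26} OpenAI. Deterministic polynomial factorization over prime fields. Preprint, October 2026.

\bibitem[Rag88]{Rag88} P.~Raghavan. Probabilistic construction of deterministic algorithms: approximating packing integer programs. \emph{J. Comput. System Sci.} 37, 1988.

\bibitem[ST20]{ST20} C.~Shangguan and I.~Tamo. Combinatorial list-decoding of Reed--Solomon codes beyond the Johnson radius. STOC 2020.

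\bibitem[Woo96]{Woo96} T.~D.~Wooley. A note on simultaneous congruences. \emph{J. Number Theory} 58, 1996.

\bibitem[YZ26]{YZ26} C.~Yuan and R.~Zhu. Explicit Reed--Solomon codes over prime fields of linear size for list decoding up to capacity. arXiv:2612.20746.

\end{thebibliography}
\end{document}
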